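\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\K}{\mathbf{k}}
\newcommand{\Kb}{\overline{\mathbf{k}}}
\newcommand{\f}{\varphi}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Af}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Ga}{\mathbf{G}_a}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Actions on affine three-space in any characteristic]{Beyond $x+x^2y+z^2+t^3=0$: multiplicative and additive actions on affine three-space in any characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

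\begin{abstract}
Over any field, we prove that a faithful $\Gm$-action on $\Af^3$ is
linearizable unless its weights are $(-1,0,1)$. Actions with those
weights come from lines in the plane, and over a perfect field they
become linearizable after one variable is adjoined. In characteristic
zero we obtain a short proof of the linearization theorem of Kaliman,
Koras, Makar-Limanov and Russell. We also prove that over any perfect
field the invariants of a nontrivial $\Ga$-action on $\Af^3$ form a
polynomial ring, which extends Miyanishi's theorem to prime
characteristic.
\end{abstract}
\maketitle

\section{Introduction}

Rings are commutative and unital. The letter $\K$ stands for a field
of characteristic $p\geq 0$, and $\Kb$ for an algebraic closure. We
write $R^{[n]}$ for a polynomial ring in $n$ variables over $R$. A
polynomial $f\in\K^{[2]}$ is a \emph{line} if
$\Kb^{[2]}/(f)\cong\Kb^{[1]}$, and a \emph{coordinate} if
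$\K^{[2]}=\K[f]^{[1]}$.

The threefold
\[
x+x^2y+z^2+t^3=0
\]
arose from the question whether every $\Gm$-action on $\Af^3$ is
linear in suitable coordinates. Over the complex numbers the answer is
yes \cite{KKMLR}, and the hard case is that of an isolated fixed point
with weights of both signs. In that case M.~Koras and P.~Russell
identified the quotient by a long analysis of open surfaces
\cite{KR2}. They also listed the contractible threefolds which could
carry a counterexample \cite{KR1}. L.~Makar-Limanov \cite{ML} and
S.~Kaliman and Makar-Limanov \cite{KML} then used additive group
actions to show that no nonlinear member of the list is $\Af^3$. The
corresponding basic result for the additive group is M.~Miyanishi's
theorem \cite{Miy2}: in characteristic zero, the ring of invariants of
a nontrivial $\Ga$-action on $\Af^3$ is $\K^{[2]}$.

Both proofs use topology, and to our knowledge both questions have
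remained open in prime characteristic. There the known results on
$\Gm$ are as follows. Actions whose weights have one sign are covered
by work of T.~Kambayashi and Russell \cite{KaR} together with
cancellation for the plane \cite{Ru,BG}. For weights of both signs,
particular candidates have been eliminated. A.~Crachiola \cite{Cr}
showed that the threefold above is not $\Af^3$ over any field.
N.~Gupta \cite{Gu} did the same for T.~Asanuma's threefolds
$x^my=f(z,t)$, where $m\geq2$ and $f$ is a line which is not a
coordinate. Asanuma \cite{As1} found nonlinearizable torus actions in
dimension four. For partial results on Miyanishi's theorem in prime
characteristic, see H.~Kojima \cite{Koj} and P.~M.~S.~Sai Krishna
\cite{SK2}.

Here we treat both groups without restricting the characteristic.
Theorem~\ref{T:Gm} says that, over any field, every faithful
$\Gm$-action on $\Af^3$ with weights other than $(-1,0,1)$ is
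linearizable. This includes all actions with an isolated fixed point,
and it implies the two nonisomorphism results just mentioned. In
characteristic zero it yields the whole theorem of \cite{KKMLR}
without using \cite{KR2,KR1,KML}. The idea is to bring in the additive
group at the start. We homogenize a translation of $\Af^3$ so that it
lowers degrees, and we build linear coordinates from the resulting
$\Ga$-action. Theorem~\ref{T:Ga} is Miyanishi's theorem over an
arbitrary perfect field.

We do not settle linearization for the weights $(-1,0,1)$ when $p>0$.
We show that this case is equivalent to the question whether
$xy=f(z,t)$ can be $\Af^3$ when $f$ is a line but not a coordinate.
This is the open case $m=1$ of Asanuma's threefolds (see
\cite[\S4]{SK1}). Over a perfect field we show that these actions too
are linearizable once a variable is adjoined.

\section{Methods}

\subsection*{Exponential maps and local slices}

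Let $R$ be a domain over $\K$. A $\Ga$-action on $\Spec R$ is given by
an \emph{exponential map}. This is a $\K$-algebra homomorphism
\[
\f=\f_U:R\to R[U],\qquad \f(g)=\sum_i D^i(g)U^i,
\]
such that $D^0$ is the identity and $\f_S\f_U=\f_{S+U}$. We write
$R^\f$ for the ring of invariants and $\deg_\f g$ for $\deg_U\f(g)$. If
$\f$ is nontrivial, an element $s$ of least positive $\f$-degree $n$
is a \emph{local slice}, and we call $D^n(s)$ its \emph{leading
coefficient}. Proofs of the following facts are in
\cite[Lemmas 2.1 and 2.2]{Cr}.

\begin{lemma}\label{L:facts}
Let $\f$ be a nontrivial exponential map on $R$.
\begin{itemize}
\item[(a)] $R^\f$ is factorially closed and algebraically closed in
$R$.
\item[(b)] If $g\neq0$ and $m=\deg_\f g$, then $D^m(g)\in R^\f$.
\item[(c)] If $s$ is a local slice with leading coefficient $q$, then
$R[1/q]$ is the polynomial ring $R^\f[1/q][s]$.
\end{itemize}
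\end{lemma}

By (a) and (b), an element $g$ which divides every $D^i(g)$ is
invariant. By (a), if $R$ is a UFD then so is $R^\f$, and prime
elements of $R^\f$ stay prime in $R$. The next criterion is of a kind
used by Russell and A.~Sathaye \cite{RS}.

\begin{lemma}\label{L:equal}
\textup{(a)} Let $R'\subseteq R$ be domains with $R'[1/q]=R[1/q]$,
where $q$ is a product of nonzero elements $\pi\in R'$ satisfying
$\pi R\cap R'=\pi R'$. Then $R'=R$.

\textup{(b)} Let $\f$ be a nontrivial exponential map on a UFD $R$,
and let $s$ be a local slice with leading coefficient $q$. Suppose
that, for each prime factor $\pi$ of $q$, the image of $s$ in
$R/\pi R$ is transcendental over $R^\f/\pi R^\f$. Then $R=R^\f[s]$.
\end{lemma}

\begin{proof}
(a): Given $g\in R$, we have $q^Ng\in R'$ for some $N$. Cancel the
factors $\pi$ one at a time.

(b): The hypothesis says that $\pi R\cap R^\f[s]=\pi R^\f[s]$. Apply
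(a) and Lemma~\ref{L:facts}(c).
\end{proof}

\begin{lemma}\label{L:luroth}
Let $C\subseteq\K^{[n]}$ be a subalgebra of transcendence degree one
such that $\Frac(C)\cap\K^{[n]}=C$. Then $C=\K[u]$ for some $u$.
\end{lemma}

\begin{proof}
By the polynomial form of L\"uroth's theorem \cite[\S1.2]{Sch}, we have
$\Frac(C)=\K(u)$ for a polynomial $u$. If $P,Q\in\K^{[1]}$ are coprime
and $P(u)/Q(u)$ is a polynomial, then B\'ezout's identity shows that
$Q(u)$ is a unit.
\end{proof}

\subsection*{Homogenization from below}

We use the homogenization of H.~Derksen, O.~Hadas and Makar-Limanov
\cite{DHML} (see also \cite{Cr}), taking lowest terms. On a polynomial
ring the sign of the resulting degree can be prescribed.

\begin{lemma}\label{L:homog}
Let $A=\K^{[n]}=\bigoplus_{d\in\Z}A_d$ be any $\Z$-grading. Suppose
that the ideal $I_+$ generated by all $A_d$ with $d>0$ is neither $0$
nor $A$. Then there are a nontrivial exponential map $\f$ on $A$ and a
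rational number $r>0$ such that $D^i(A_d)\subseteq A_{d-ir}$ for all
$i$ and $d$. (Here $A_e=0$ if $e\notin\Z$.)
\end{lemma}

\begin{proof}
Write $A=\K[X_1,\dots,X_n]$, and consider the $n$ exponential maps
which add $U$ to one variable. Their coefficients are the divided
partial derivatives. If all of these sent each $A_d$ into
$\bigoplus_{e\geq d}A_e$, they would preserve $I_+$ by the Leibniz
rule. But a nonzero ideal preserved by all divided partial derivatives
contains $1$. So for one of these maps $\psi$, and some homogeneous
$g$, a coefficient of $\psi(g)$ has a nonzero component of degree less
than $\deg g$.

Choose finitely many homogeneous generators $g_l$ of $A$, one of them
being $g$. Let $r$ be the largest of the numbers $(\deg g_l-j)/i$ for
which $i\geq1$ and the $U^i$-coefficient of $\psi(g_l)$ has a nonzero
component of degree $j$. Then $r>0$. Give $U$ the degree $r$. All
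terms of $\psi(g_l)$ have degree at least $\deg g_l$. Hence for
$h\in A_d$ all terms of $\psi(h)$ have degree at least $d$. Let
$\f(h)$ be the part of degree exactly $d$, and extend linearly.

Then $\f$ is a degree preserving homomorphism which is the identity
modulo $U$. Comparing terms of degree $d$ in
$\psi_S\psi_U(h)=\psi_{S+U}(h)$ gives $\f_S\f_U=\f_{S+U}$. Finally,
$\f$ is nontrivial because the maximum defining $r$ is attained.
\end{proof}

\subsection*{Units modulo an invariant prime}

In place of topology we use two facts about tame symbols. First, for
$A=\K^{[n]}$ the complex
\begin{equation}\label{E:gersten}
K_2(\Frac A)\longrightarrow
\bigoplus_{\operatorname{ht}\mathfrak p=1}\Frac(A/\mathfrak p)^*
\xrightarrow{\ \dv\ }\bigoplus_{\operatorname{ht}\mathfrak q=2}\Z
\tag{$\star$}
\end{equation}
is exact in the middle, by homotopy invariance
\cite[Proposition 8.6]{Rost}. Second, let $L$ be a field. An element
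of $K_2(L(s))$ with trivial tame symbol at every maximal ideal of
$L[s]$ comes from $K_2(L)$ \cite[Theorem 2.3]{Mil}.

\begin{lemma}\label{L:units}
Let $\f$ be a nontrivial exponential map on $A=\K^{[n]}$, and put
$B=A^\f$. Let $y,\pi\in B$ be nonassociate primes, and suppose that
$A/yA$ is a UFD. Then every unit of $(A/\pi A)[1/y]$ lies in
$\Frac(B/\pi B)$.
\end{lemma}

\begin{proof}
Let $w$ be such a unit. The cycle $\dv(w)$ involves only height two
primes which contain $y$. Since $A/yA$ is a UFD, it equals $\dv(w')$
for some $w'\in\Frac(A/yA)^*$. By \eqref{E:gersten}, some
$\alpha\in K_2(\Frac A)$ has tame symbol $w$ at $\pi$, symbol $1/w'$
at $y$, and trivial symbol at every other height one prime.

Put $L=\Frac B$ and let $s$ be a local slice. Then $L[s]$ is a
localization of $A$ in which $y$ and $\pi$ are units. So $\alpha$ comes
from $K_2(L)$. The $\pi$-adic valuation of $\Frac A$ restricts to the
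$\pi$-adic valuation of $L$, whose residue field is $\Frac(B/\pi B)$.
Therefore the tame symbol $w$ belongs to that field.
\end{proof}

\section{The multiplicative group}

From now on $A=\K^{[3]}$. A $\Gm$-action on $\Af^3$ is a $\Z$-grading
$A=\bigoplus A_d$. It is \emph{linearizable} if $A$ is generated by
three homogeneous elements. It is \emph{faithful} if the degrees which
occur generate $\Z$. A nontrivial grading becomes faithful after
division by a common factor.

The fixed locus of a $\Gm$-action has the same $\ell$-adic Euler
characteristic as the ambient variety \cite{BB}. Here that number is
$1$, so there is a fixed point $o$ over $\Kb$. Its ideal $\m$ is
homogeneous. The \emph{weights} are the degrees of a homogeneous basis
of $\m/\m^2$, taken up to order.

\begin{theorem}\label{T:Gm}
Let $\K$ be any field, and let $\Gm$ act faithfully on $\Af^3$.
\begin{itemize}
\item[(a)] If the weights are not $(-1,0,1)$, the action is
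linearizable.
\item[(b)] If the weights are $(-1,0,1)$, then $A_0=\K^{[2]}$ and
$A=A_0[y,z]/(yz-f)$, where $\deg y=-1$, $\deg z=1$, and $f\in A_0$ is
a line. The action is linearizable if and only if $f$ is a coordinate.
\end{itemize}
\end{theorem}

We draw two consequences before giving the proof.

\begin{corollary}\label{C:stable}
If $p=0$, every $\Gm$-action on $\Af^3$ is linearizable. If $\K$ is
perfect, every such action becomes linearizable after one homogeneous
variable is adjoined.
\end{corollary}

\begin{proof}
Only case (b) needs attention. Since $\K$ is perfect, $A_0/(f)$ is a
polynomial ring over $\K$, generated by the class of some
$\tau\in A_0$. If $p=0$, then $f$ is a coordinate by the
Abhyankar--Moh--Suzuki theorem \cite{AM,Su}.

In general we use Asanuma's Rees algebra argument \cite{As2}. Write
$A_0=\K[h,s]$, with $h\equiv P(\tau)$ and $s\equiv Q(\tau)$ modulo
$f$. Adjoin a variable $w$ of degree $1$, and put $W=yw$. Then
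\[
\tau'=\tau+W,\qquad h'=h-P(\tau'),\qquad s'=s-Q(\tau')
\]
generate $A_0[W]$. In this ring $(h',s')\subseteq(f,W)$ are primes of
height two, so they are equal. Hence
\[
A[w]=A_0[W][y,f/y,W/y]=\K[\tau',y,h'/y,s'/y],
\]
and the four generators are homogeneous.
\end{proof}

The next corollary concerns the hypersurfaces of Koras and Russell.
The choice $P=-(U+U^2+V)$, $(\alpha,\beta,\gamma)=(1,2,3)$ gives
$x+x^2y+z^2+t^3=0$.

\begin{corollary}
Let $P\in\K[U,V]$ be such that $P(U,0)$ has degree at least two and a
simple root at $0$. Let $\alpha\geq1$ and $\beta,\gamma\geq2$ be
pairwise coprime. Then, for any field $\K$,
\[
R=\K[x,y,z,t]/\bigl(t^\gamma-y^{-\alpha}P(y^\alpha x,y^\alpha z^\beta)\bigr)
\ncong\K^{[3]}.
\]
\end{corollary}

\begin{proof}
Give $x,y,z,t$ the degrees
$\alpha\beta\gamma,-\beta\gamma,\alpha\gamma,\alpha\beta$. The last
three are the weights at the origin. Let $J$ be the ideal generated by
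the homogeneous elements whose degree is not divisible by
$\beta\gamma$. If $R\cong\K^{[3]}$, the action is linearizable, and so
$R/J$ is a polynomial ring. But $J=(z,t)$, and
$R/J=\K[x,y]/(y^{-\alpha}P(y^\alpha x,0))$ is not a domain.
\end{proof}

We begin the proof of Theorem~\ref{T:Gm} with a local observation.
Suppose $\K=\Kb$, and choose homogeneous $x_1,x_2,x_3$ which give a
basis of $\m/\m^2$. For each $N$ we have
$A/\m^N=\K[x_1,x_2,x_3]/(x_1,x_2,x_3)^N$ as graded rings. Therefore
\begin{equation}\label{E:taylor}
\text{the expansion of $g\in A_d$ in $\K[[x_1,x_2,x_3]]$ has only
monomials of degree $d$.}\tag{$\dagger$}
\end{equation}
In particular the weights generate $\Z$. Let $I_+$ and $I_-$ be the
ideals generated by the elements of positive and of negative degree.
The fixed scheme is $\Spec A/(I_++I_-)$. It is smooth, by
\eqref{E:taylor} applied at each of its points.

The first lemma is known \cite{KaR}. We recall the argument.

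\begin{lemma}\label{L:onesign}
If no weight is negative, the action is linearizable.
\end{lemma}

\begin{proof}
By \eqref{E:taylor} the grading is nonnegative. Hence $A_0=A/I_+$ is
smooth. It is also factorially closed in $A$, and so it is a UFD. The
graded $A_0$-module $I_+/I_+^2$ is projective, so it lifts to a graded
submodule $N\subseteq I_+$. The map $\Sym_{A_0}N\to A$ is a surjection
between domains of dimension three, hence an isomorphism.

If $\dim A_0\leq1$, then $A_0$ is $\K$ or $\K^{[1]}$ by
Lemma~\ref{L:luroth}, and the homogeneous components of $N$ are free.
If $\dim A_0=2$, then $N$ has rank one and is free. So $A=A_0[z]$ with
$z$ homogeneous, and $A_0=\K^{[2]}$ because cancellation for the plane
holds over every field \cite{Ru,BG}.
\end{proof}

We may reverse the sign of the grading. So we assume from now on that
the weights are
\[
(-a,b,c),\qquad a,c>0,\quad 0\leq b\leq c,
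\]
and that $a\geq c$ if $b=0$. We number $x_1,x_2,x_3$ accordingly. We
will use freely that factors of a nonzero homogeneous element in a
$\Z$-graded domain are homogeneous.

\begin{lemma}\label{L:y}
\textup{(a)} $I_-=yA$ for a homogeneous prime $y$ of degree $-a$, and
one may take $x_1=y$.

\textup{(b)} If $b>0$, then $(A/yA)\otimes\Kb=\Kb[x_2,x_3]$.

\textup{(c)} If $b=0$, then $I_+=zA$ for a homogeneous prime $z$ of
degree $c$. Moreover $(A/(y,z))\otimes\Kb=\Kb^{[1]}$ and
$(A/yA)\otimes\Kb=\Kb^{[2]}$.
\end{lemma}

\begin{proof}
Suppose an ideal of $A$ is generated over $\Kb$ by a homogeneous prime
element. Then it is a height one prime of $A$, hence principal, and
its generator is a scalar multiple of that element. So we may assume
$\K=\Kb$.

(a): Write $x_1=ye$ with $y\in\m$ prime. Since $x_1\notin\m^2$, the
homogeneous element $e$ is not in $\m$. So $\deg e=0$, and we may
replace $x_1$ by $y$. By \eqref{E:taylor}, an element of negative
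degree is divisible by $y$ in the completion of $A_\m$. It is then
divisible by $y$ in $A_\m$, and so in $A$.

(b): The domain $A/yA$ embeds in its completion $\K[[x_2,x_3]]$. Since
$b,c>0$, homogeneous elements have finite expansions there.

(c): The first claim is (a) with the signs reversed. The domain $A/yA$
is nonnegatively graded, and $z$ generates its ideal of positive
degree. So it is a polynomial ring in $z$ over its degree zero part,
which is $A/(y,z)$. The fixed scheme $\Spec A/(y,z)$ is thus a smooth
irreducible affine curve. Its Euler characteristic is $1$, so it is
$\Af^1$.
\end{proof}

Now let $\f$ be the exponential map given by Lemma~\ref{L:homog}. Each
$D^i(y)$ lies in $A_{-a-ir}\subseteq yA$. Therefore \emph{$y$ is
invariant}. Put
\[
B=A^\f,\qquad \Lambda=\K[y,y^{-1}],\qquad A'=A[1/y],\qquad
C=B[1/y]=(A')^\f.
\]
These are graded UFDs, and their formation commutes with extension of
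$\K$. A homogeneous element of $A$ not divisible by $y$ has
nonnegative degree, and hence $A'_0=A_0$.

\begin{lemma}\label{L:kernel}
$C=\Lambda[h]$ for some homogeneous $h$.
\end{lemma}

\begin{proof}
The ring $C$ has transcendence degree two and is integral over
$C_0[y,y^{-1}]$. So $C_0=B\cap A_0$ has transcendence degree one. An
element of $\Frac(C_0)\cap A$ is invariant and has degree zero. Thus
$C_0=\K[u]$ by Lemma~\ref{L:luroth}. The homogeneous elements of $C$
with degree in $a\Z$ are those of the form $y^jP(u)$. If there are no
others, take $h=u$.

Suppose that there are others, and first let $\K=\Kb$. Then $C$ has a
homogeneous prime $h$ of degree $d\notin a\Z$. By \eqref{E:taylor},
setting $x_2=x_3=0$ defines a graded $\Lambda$-algebra homomorphism
$\varepsilon:C\to\Lambda$. Subtracting a constant from $u$, we may
assume $\varepsilon(u)=0$. Also $\varepsilon(h)=0$, since $\Lambda_d=0$.
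The domain $C/hC$ has transcendence degree at most one and maps onto
$\Lambda$, so $\ker\varepsilon=hC$.

It follows that every nonzero homogeneous element of $C$ is $h^ig$
with $\varepsilon(g)\neq0$. Then $\deg g\in a\Z$, so $g=y^jP(u)$ with
$P(0)\neq0$. In particular $u=h^iy^jP(u)$ for some such $i,j,P$. Here
$h^iy^j\in C_0=\K[u]$, so $P(u)$ divides $u$ in $\K[u]$ and is
constant. Hence $u\in\Lambda[h]$, and $C=\Lambda[h]$.

For general $\K$ we have shown that
$C\otimes\Kb=\Kb[y,y^{-1},\tilde h]$ with $d=\deg\tilde h\notin a\Z$.
The part of degree $d$ of this ring is $\tilde h\,\Kb[u]$. So $C_d$ is
a free $\K[u]$-module of rank one. A generator $h$ is a scalar
multiple of $\tilde h$, and therefore $C=\Lambda[h]$.
\end{proof}

\begin{lemma}\label{L:slice}
$A'=\Lambda[h,s]$ for some homogeneous $s$.
\end{lemma}

\begin{proof}
Nonzero homogeneous elements of $\Lambda$ are units. So the division
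algorithm shows that each homogeneous ideal of $C=\Lambda[h]$ is
generated by one homogeneous element.

Let $n$ be the least positive $\f$-degree on $A'$, and let $M$ be the
graded $C$-module of elements of $\f$-degree at most $n$. Then
$D^n(M)$ is a nonzero homogeneous ideal of $C$. Choose a homogeneous
$s\in M$ such that $q=D^n(s)$ generates it. These conditions persist
over $\Kb$, and the equality $A'=C[s]$ can be checked there. So we
assume $\K=\Kb$. By Lemma~\ref{L:y}, $A/yA$ is then a UFD.

Let $\pi$ be a prime factor of $q$. After multiplication by a power of
$y$, it is a homogeneous prime of $B$ not associate to $y$. Since
homogeneous ideals of $C$ are principal, nonzero homogeneous elements
of $C/\pi C$ are units. By Lemma~\ref{L:equal}(b), it suffices to show
that the image $\bar s$ of $s$ in $A'/\pi A'$ is transcendental over
$C/\pi C$.

Suppose it is algebraic. We claim that $\bar s\in C/\pi C$, and we may
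assume $\bar s\neq0$. Take a homogeneous relation for $\bar s$ of
least degree in $\bar s$. Its constant term is nonzero, hence a unit,
so $\bar s$ is a unit of $A'/\pi A'$. By Lemma~\ref{L:units}, we have
$g_1\bar s=g_2$ with $g_1,g_2\in C/\pi C$ and $g_1\neq0$. Passing to a
homogeneous component, we may take $g_1$ to be a unit. This proves the
claim.

Thus $s=g+\pi s'$ with $g\in C$ and $s'\in A'$. Then $s'\in M$, and
$q=\pi D^n(s')\in\pi qC$. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Gm}]
By Lemmas~\ref{L:onesign} and~\ref{L:slice}, we may assume that the
weights are $(-a,b,c)$ as above and that $A'=\Lambda[h,s]$ with $h,s$
homogeneous. There are three cases.

\smallskip\noindent\emph{Case 1: $b>0$.}
By Lemma~\ref{L:y}(b), the fixed scheme is a single $\K$-rational
point $o$. So we can choose homogeneous parameters $y,z,t\in A$ at $o$
of degrees $-a,b,c$, and \eqref{E:taylor} holds over $\K$. This gives
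an embedding $A'\subseteq\Lambda[[z,t]]$, in which an element of
$A'_d$ has the form
\[
\sum_{i,j\geq0}\lambda_{ij}\,y^{(bi+cj-d)/a}z^it^j,\qquad
\lambda_{ij}\in\K.
\]
Only integer exponents occur. If none is negative, the element lies in
$A$, because divisibility by $y$ can be tested in the completion.

Subtract from $h$ and $s$ their constant terms, which are homogeneous
elements of $\Lambda$. Then $z$ and $t$ are polynomials in $h,s$ over
$\Lambda$ without constant term. Their linear parts $h'$ and $s'$ are
homogeneous of degrees $b$ and $c$, and
\[
h'\equiv z,\qquad s'\equiv t\pmod{(z,t)^2\Lambda[[z,t]]}.
\]
These congruences show that the matrix expressing $h',s'$ in terms of
$h,s$ is invertible over $\Lambda$. So $A'=\Lambda[h',s']$.

In the expansion of $h'$ we have $(i,j)\neq(0,0)$, and so
$bi+cj\geq b$. Thus $h'\in A$, and we may take $z=h'$ as a parameter.
In the expansion of $s'$, a negative power of $y$ can occur only when
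$j=0$ and $bi<c$. There are finitely many such terms, and they lie in
$z^2\Lambda[z]$. Subtracting them from $s'$ gives a homogeneous
$t'\in A$ such that $A'=\Lambda[z,t']$ and $y,z,t'$ are parameters at
$o$. Then $z$ and $t'$ are algebraically independent modulo $y$. By
Lemma~\ref{L:equal}(a), $A=\K[y,z,t']$.

\smallskip
In the other two cases $b=0$, and we take $z$ from
Lemma~\ref{L:y}(c). A homogeneous element of $A$ divisible by neither
$y$ nor $z$ has degree zero. Hence $A=A_0[y,z]$.

\smallskip\noindent\emph{Case 2: $b=0$ and $a\geq2$.}
Since $a$ and $c$ are coprime, $\deg z\notin a\Z$. So one of $h,s$, say
$s$, has degree outside $a\Z$ and is therefore divisible by $z$ in
$A'$. Now $h$ and $s$ are nonassociate primes of $A'$. It follows that
$s=\lambda y^iz$ with $\lambda\in\K^*$, and that $h=y^jg$ with
$g\in A_0$. Thus $A'=\Lambda[z,g]$. Taking degree zero gives
$A_0=\K[y^cz^a,g]$, and so $A=\K[y,z,g]$.

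\smallskip\noindent\emph{Case 3: $b=0$ and $a=c=1$.}
Multiply $h$ and $s$ by powers of $y$ so that they have degree zero.
Then $A_0=A'_0=\K[h,s]$. Put $f=yz\in A_0$. The natural map
$A_0[Y,Z]/(YZ-f)\to A$ is a surjection between domains of dimension
three, hence an isomorphism. Since $A_0/(f)=A/(y,z)$, the polynomial
$f$ is a line by Lemma~\ref{L:y}(c).

If $A_0=\K[f,g]$, then $A=\K[y,z,g]$. Conversely, three homogeneous
generators of $A$ have degrees $-1,0,1$. Those of degrees $-1$ and $1$
generate $I_-$ and $I_+$, so they are scalar multiples of $y$ and $z$.
If $g$ is the third, then $A_0=\K[f,g]$.
\end{proof}

\section{The additive group}

\begin{theorem}\label{T:Ga}
Let $\K$ be a perfect field, and let $\f$ be a nontrivial exponential
map on $A=\K^{[3]}$. Then $A^\f=\K^{[2]}$.
\end{theorem}

When $A^\f$ is regular, this follows from Russell's work \cite{Ru}. The
task is to exclude singularities. As in Miyanishi's proof \cite{Miy2},
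the last surface to be excluded is $z^2+x^3+y^5=0$. In characteristic
zero one reaches it through the structure theory of open surfaces of
Miyanishi and S.~Tsunoda \cite{MT}. We reach it by computing an
associated graded ring.

Invariants commute with field extension, and the plane has no
nontrivial separable forms \cite{Kam}. So we assume $\K=\Kb$. Put
$B=A^\f=A\cap\Frac B$. This is a UFD with $B^*=\K^*$. It has
transcendence degree two, so it is finitely generated by Zariski's
theorem \cite{Nag}. Let $Y=\Spec B$, and let $\rho:\Af^3\to Y$ be the
quotient map.

Since $\Frac A=(\Frac B)(s)$, the map $\rho$ is separable, and $Y$ is
rational by Castelnuovo's criterion \cite{Zar}. A maximal ideal of $B$
contains two nonassociate primes, which stay prime in $A$. So the
fibers of $\rho$ have dimension at most one.

A \emph{cylinder} is a nonempty open subset of the form
$\Spec R^{[1]}$. The first lemma is a form of Miyanishi's
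characterization of the plane \cite{Miy1}.

\begin{lemma}\label{L:cylinder}
If $Y$ contains a cylinder, then $B=\K^{[2]}$.
\end{lemma}

\begin{proof}
Since $B$ is a UFD, the cylinder is a principal open set. So
$B[1/g]=R[v]$ with $v$ a variable and $g\in R^*$. For large $N$, the
$R$-algebra map $v\mapsto v+g^NU$ restricts to a nontrivial
exponential map $\psi$ on $B$. The ring $B^\psi$ is factorially closed
in $A$, so $B^\psi=\K[u]$ by Lemma~\ref{L:luroth}.

Choose a local slice $s$ for $\psi$ whose leading coefficient
$q\in\K[u]$ has least degree. Let $u-\lambda$ divide $q$. If $s$ were
algebraic over $\K$ modulo $u-\lambda$, we could write
$s=\mu+(u-\lambda)s'$ with $\mu\in\K$. Then $s'$ would contradict the
choice of $s$. So $B=\K[u,s]$ by Lemma~\ref{L:equal}(b).
\end{proof}

We use the terminology of \cite{Kol} for singularities of pairs.

\begin{lemma}\label{L:mmp}
Suppose that $Y$ contains no cylinder. Then $Y=S\setminus E$, where
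$S$ is a normal projective surface of Picard number one, $E$ is an
irreducible curve, $(S,E)$ is plt, and $-(K_S+E)$ is ample.
\end{lemma}

\begin{proof}
Resolve a projective closure of $Y$. This gives a smooth projective
surface $V$ and a simple normal crossing divisor $D$ whose complement
is the smooth locus $Y^\circ$ of $Y$. The part $D_\infty$ of $D$ lying
at infinity is connected and supports a divisor of positive
self-intersection. The rest of $D$ lies over the singular points of
$Y$. Since $B$ is a UFD with $B^*=\K^*$, the components of $D$ form a
basis of $\Pic V$.

Let $H\subset\PP^3$ be the plane at infinity. There is an open set
$W\subseteq\PP^3$, with complement of codimension at least two, on
which $\rho$ defines a morphism to $V$ with $\rho^{-1}(D)\subseteq H$.
By separability, pulling back forms gives a nonzero map
\[
\rho^*\OO_V(K_V+D)\longrightarrow
\Omega^2_{\PP^3}(\log H)|_W\cong\OO_W(-2)^{\oplus3}.
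\]
So $\rho^*(K_V+D)$ has negative degree on a general line. The pullback
of an effective divisor has nonnegative degree there. Hence $K_V+D$ is
not pseudoeffective.

The minimal model program for surfaces holds in every characteristic
\cite{Tan}. It gives a birational morphism $\mu:V\to S$ such that $S$
is $\mathbf Q$-factorial and $(S,\Delta)$ is dlt, where
$\Delta=\mu_*D$. Moreover, either $S$ is fibered over a curve with
$K_S+\Delta$ negative on the fibers, or $S$ has Picard number one and
$-(K_S+\Delta)$ is ample. Apart from finitely many points,
$S\setminus\Delta$ is an open subset of $Y^\circ$.

In the first case the generic fiber has arithmetic genus zero, and
$\Delta$ has degree at most one on it. The degree is not zero, since
$Y$ contains no complete curve. So the generic fiber is a projective
line which meets $\Delta$ in one rational point. This gives a cylinder
in $Y$, contrary to hypothesis.

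We are therefore in the second case. Suppose that $\Delta$ has two
components $E_1,E_2$. Since $S$ is rational of Picard number one, some
rational function has divisor $n_1E_1-n_2E_2$ with $n_1,n_2>0$. Its
points of indeterminacy lie in $E_1\cap E_2$, where the dlt pair
$(S,\Delta)$ has simple normal crossings. They are resolved by
repeatedly blowing up nodes of the boundary. With the reduced total
transform as the new boundary, the log canonical divisor is the
pullback of $K_S+\Delta$. It is therefore negative on the fibers of
the resulting fibration. After Stein factorization, the previous
paragraph again gives a cylinder.

The divisor $D_\infty$ cannot be contracted entirely. So $\Delta=E$ is
irreducible and comes from $D_\infty$, and $(S,E)$ is plt. Comparing
Picard numbers, we see that $\mu$ contracts the other components of
$D$ and no further curve. Hence $\mu^{-1}(E)=D_\infty$, and
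$S\setminus E=Y$.
\end{proof}

\begin{lemma}\label{L:E8}
Either $B=\K^{[2]}$ or $B\cong\K[x,y,z]/(z^2+x^3+y^5)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:cylinder} we may take $(S,E)$ as in
Lemma~\ref{L:mmp}. Let $\nu:S'\to S$ be the minimal resolution and
$E'$ the strict transform of $E$. Write
\[
K_{S'}+E'+\Gamma=\nu^*(K_S+E),
\]
where $\Gamma$ is exceptional with coefficients in $[0,1)$.

We recall the structure of plt surface pairs, which does not depend on
the characteristic \cite[\S3.3]{Kol}. The singularities of $S$ are
rational, and $E\cong E'$ is smooth. Let $p_1,\dots,p_r$ be the
singular points of $S$ on $E$. Over $p_i$ lies a chain of smooth
rational curves, which $E'$ meets once, transversally, in an end
curve. Let $m_i$ be the absolute value of the determinant of the
chain. That end curve has coefficient $1-1/m_i$ in $\Gamma$. Its
coefficient in $\nu^*E$ is $q_i/m_i$, where $0<q_i<m_i$ and $m_i/q_i$
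is the continued fraction of the chain in lowest terms. By adjunction
and the inequality $(K_S+E)\cdot E<0$, we get $E\cong\PP^1$ and
\begin{equation}\label{E:adj}
(K_S+E)\cdot E=-2+\sum_i(1-1/m_i)<0.
\end{equation}
Consider the $\mathbf Q$-divisor $L=E'|_{E'}+\sum(q_i/m_i)p_i$ on $E$.
Its degree is $E^2>0$.

\smallskip\noindent\emph{Step 1: the numbers $m_i$.}
The curve $E'$ and the exceptional curves of $\nu$ form a basis of the
unimodular lattice $\Pic S'$. So each connected component of their
union has an intersection matrix of determinant $\pm1$. For the
component containing $E'$, this says that
\[
\deg L=1/m,\qquad m=m_1\cdots m_r.
\]
The denominator of $\deg L$ divides the least common multiple of the
$m_i$, so the $m_i$ are pairwise coprime. By \eqref{E:adj}, either
$r\leq2$, or $r=3$ and $\{m_i\}=\{2,3,5\}$. If $r<2$, we add points
$p_i$ with $m_i=1$ to make $r=2$.

\smallskip\noindent\emph{Step 2: the graded ring.}
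Filter $B$ by the spaces $H^0(S,nE)$. For $n\geq1$, put
$N=\lceil n\nu^*E-\Gamma\rceil$. Then $\nu_*\OO(N)=\OO_S(nE)$ and
$N|_{E'}=\lfloor nL\rfloor$. The divisor $N-E'-K_{S'}$ is numerically
equivalent over $S$ to an exceptional divisor with coefficients in
$[0,1)$. Hence $R^1\nu_*\OO(N-E')=0$, by the vanishing theorem for
birational morphisms of surfaces \cite[Theorem 10.4]{Kol}. We obtain
exact sequences
\[
0\to\OO_S((n-1)E)\to\OO_S(nE)\to\OO_E(\lfloor nL\rfloor)\to0.
\]
By \eqref{E:adj} we have $\deg\lfloor nL\rfloor>-2$, so the last sheaf
has no $H^1$. Also $H^1(S,\OO_S)=0$, since $S$ is normal and rational.
By induction $H^1(S,nE)=0$ for all $n\geq0$. Therefore
\[
\gr(B)=\bigoplus_{n\geq0}H^0(E,\lfloor nL\rfloor).
\]

This is one of the graded factorial rings described by S.~Mori
\cite{Mori}, and we can compute it directly. To a nonzero element $g$
of degree $n$ attach the effective divisor $\dv(g)+nL$, which
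determines $g$ up to a scalar. The divisor $(m/m_i)L-p_i/m_i$ has
degree zero and is integral away from $p_i$. So it is integral and
principal. Thus there is an element $x_i$ of degree $m/m_i$ with
divisor $p_i/m_i$. Every point of $E$ is the divisor of an element of
the two-dimensional space $\gr(B)_m$, and any two of the $x_i^{m_i}$
span this space. It follows that the $x_i$ generate $\gr(B)$.

If $r=2$, then $B$ is generated by two elements, and $B=\K^{[2]}$. If
$r=3$, the three elements $x_i^{m_i}$ satisfy a linear relation with
nonzero coefficients. Rescaling them and lifting to $B$, we get
\begin{equation}\label{E:P}
B=\K[x,y,z]/(P),\qquad
P=z^2+x^3+y^5+(\text{terms of weight less than }30),
\end{equation}
where $x,y,z$ have weights $10,6,15$. We assume this from now on.

\smallskip\noindent\emph{Step 3: $Y$ is singular.}
The congruence $\sum q_i/m_i\equiv1/30\pmod\Z$ forces every $q_i$ to
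be $1$. So the three chains are single curves with self-intersections
$-2,-3,-5$. By \eqref{E:adj}, $K_S\equiv-2E$. If $Y$ were smooth, we
would have
\[
K_{S'}^2=\frac4{30}-\sum_i\frac{(m_i-2)^2}{m_i}=-2.
\]
But $S'$ would be a rational surface of Picard number four, so that
$K_{S'}^2=6$. Hence $Y$ has a singular point. We move it to the
origin, which preserves the shape of \eqref{E:P}.

\smallskip\noindent\emph{Step 4: removing the lower terms.}
The singular point is rational, and by Step~1 its intersection matrix
has determinant $\pm1$. So its complete local ring is a UFD
\cite[\S17]{Lip}. This ring has no surjection onto $\K[[\tau]]$: the
kernel would be principal, and the ring would be regular. In other
words, no smooth formal curve on $Y$ passes through the origin.

A smooth point of the projectivized tangent cone would give such a
curve by Hensel's lemma. So the quadratic part of $P$ is a square.
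After adding a linear form in $x,y$ to $z$, it is $z^2$. Listing the
monomials of weight less than $30$, we now have
\[
P=z^2+\alpha zy^2+Q(x,y)+\beta y^4+\gamma xy^3+y^5,
\]
where $Q$ is a cubic form, monic in $x$. If $Q(w,1)$ had a simple
root, Hensel's lemma would give a curve $(x,y,z)=(\tau w,\tau,0)$ with
$w\in\K[[\tau]]$. So $Q$ is a cube, and after adding a multiple of $y$
to $x$ we have $Q=x^3$. After adding a multiple of $y^2$ to $z$ we
also have $\beta=0$. These substitutions preserve the displayed shape
of $P$.

The curves $(0,\tau,\tau^2w)$ and $(\tau^2w,\tau,0)$ lie on $Y$ when,
respectively,
\[
w^2+\alpha w+\tau=0,\qquad \tau w^3+\gamma w+1=0.
\]
The first equation is solvable in $\K[[\tau]]$ if $\alpha\neq0$, and
the second if $\gamma\neq0$. Hence $\alpha=\gamma=0$, and
$P=z^2+x^3+y^5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Ga}]
By Lemma~\ref{L:E8}, it remains to exclude
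$B=\K[x,y,z]/(z^2+x^3+y^5)$. In that case $x,y,z$ are pairwise
nonassociate primes of $B$, hence of $A$.

Suppose that $p\in\{2,3,5\}$. Let $f^m$ and $g^n$ be the two terms of
the relation whose exponents differ from $p$. For each partial
derivative $\partial$ of $A$,
\[
mf^{m-1}\partial f=-ng^{n-1}\partial g.
\]
If $\partial f\neq0$, then $\partial g\neq0$, while $g$ divides
$\partial f$ and $f$ divides $\partial g$. So each of $f,g$ has smaller
total degree than the other, which is absurd. Thus all partial
derivatives of $f$ vanish, and $f$ is a $p$th power. But $f$ is prime.

Suppose that $p=0$ or $p>5$. By Klein's description,
$B=\K[u,v]^G$, where $G$ is the binary icosahedral group, of order
$120$. The quotient map is an \'etale $G$-torsor over the complement
of the singular point of $Y$. Pull it back by $\rho$. We get a
$G$-torsor over the complement in $\Af^3$ of a set of codimension at
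least two. By purity it extends to $\Af^3$. It is then trivial, since
$\Af^3$ has no nontrivial connected Galois \'etale cover of degree
invertible in $\K$. A section gives a $B$-algebra homomorphism
$\K[u,v]\to A$, which is injective because $\K[u,v]$ is a domain
integral over $B$. As $B$ is algebraically closed in $A$, we get
$\K[u,v]=B$, a contradiction.
\end{proof}

We close with the case left open. When $p>0$ there are lines which are
not coordinates, such as $f=h^{p^2}+s+s^{lp}$ with $l\geq2$ prime to
$p$. By Theorem~\ref{T:Gm}, a nonlinearizable $\Gm$-action on $\Af^3$
exists over $\K$ if and only if $\K[y,z,h,s]/(yz-f)\cong\K^{[3]}$ for
some line $f\in\K[h,s]$ which is not a coordinate. These rings have
homogeneous exponential maps which lower degrees and others which
raise them, so Lemma~\ref{L:homog} does not distinguish them from
$\K^{[3]}$.

\end{document}
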